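\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{Conj}{Conjecture}[section]
\newtheorem{Question}{Question}

\begin{document}

\title{Sharp bounds for two-distance sets and few-distance sets\\ with fixed distances}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Larman, Rogers and Seidel showed in 1977 that if a two-distance set in $\mathbb R^d$ has more than $2d+3$ points, then its squared distances have ratio $(k-1)/k$ for an integer $k\geq2$. We determine the maximum size of such a set for every fixed $k$ and all large $d$. It is the largest number of $k$-subsets of a $(d+1)$-set that pairwise share at most one element, and every extremal set comes from such a family. We also determine, for large $d$, the maximum size of a spherical two-distance set with fixed angles whenever that maximum is superlinear. For any number of fixed distances, we prove that the Deza--Erd\H{o}s--Frankl bound for set systems holds for arbitrary Euclidean point sets in high dimensions.
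\end{abstract}

\section{Introduction}
A finite subset of $\mathbb R^d$ is an $s$-distance set if at most $s$ distances occur between its distinct points. Bannai, Bannai and Stanton \cite{BBS} and Blokhuis \cite{Blokhuis} proved that such a set has at most $\binom{d+s}{s}$ points. This bound does not depend on the distances, but the distances of a large set are severely restricted.

\begin{theorem}[\cite{LRS}]\label{thm:LRS}
If a two-distance set in $\mathbb R^d$ with distances $\delta_1>\delta_2$ has more than $2d+3$ points, then $\delta_2^2/\delta_1^2=(k-1)/k$ for some integer $k\geq2$.
\end{theorem}

Nozaki \cite{Nozaki} found integrality conditions of this kind for every $s$.

The study of fixed distances in growing dimension goes back to the work of Lemmens and Seidel \cite{LS} on equiangular lines. For $-1\leq\beta<\alpha<1$, let $N_{\alpha,\beta}(d)$ be the maximum number of unit vectors in $\mathbb R^d$ with pairwise inner products in $\{\alpha,\beta\}$. Bukh \cite{Bukh} proved that $N_{\alpha,\beta}(d)=O(d)$ when $\beta<0$, and Balla, Dr\"axler, Keevash and Sudakov \cite{BDKS} extended his theorem to several angles. Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ1} solved the case $\beta=-\alpha$ asymptotically, and further cases with $\beta<0$ are treated in \cite{JTYZZ2,JP}.

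By Theorem \ref{thm:LRS} and Bukh's bound, $N_{\alpha,\beta}(d)$ can be superlinear only if
\begin{equation}\label{eq:quadratic}
\beta\geq0\qquad\text{and}\qquad k:=\frac{1-\beta}{\alpha-\beta}\ \text{ is an integer}.
\end{equation}
In this range the growth is quadratic \cite{LRS}. Let $D(v,k)$ be the \emph{packing number}, the maximum number of $k$-subsets of a $v$-set that pairwise share at most one element. The incidence vectors of such a packing form a two-distance set in a hyperplane of $\mathbb R^v$, with squared ratio $(k-1)/k$. This gives about $d^2/(k(k-1))$ points in $\mathbb R^d$, whereas the general upper bounds \cite{Blokhuis,Musin} are about $d^2/2$. The following question therefore remains.

\begin{Question}\label{q:main}
Fix an integer $k\geq2$ and let $d$ be large. What is the maximum size of a two-distance set in $\mathbb R^d$ with squared ratio $(k-1)/k$? What is $N_{\alpha,\beta}(d)$ under condition \eqref{eq:quadratic}?
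\end{Question}

The case $k=2$ is tied to graphs with least eigenvalue $-2$ \cite{CGSS}; see \cite{Bu} for recent work on this ratio. Landjev and Vorob'ev \cite{LV} answered the analogous question for subsets of $\{0,1\}^d$. For general point sets and $k\geq3$, we are not aware of an earlier determination even of the leading constant.

We answer Question \ref{q:main} for every $k$. The method applies to any number $s\geq2$ of distances, and we state the general result first. Given $\delta_1>\dots>\delta_s>0$, rescale so that $\delta_1^2-\delta_2^2=2$, and put
\[
k=\frac{\delta_1^2}{2},\qquad \ell_i=\frac{\delta_1^2-\delta_i^2}{2},\qquad L=\{\ell_1,\dots,\ell_s\}.
\]
These are real numbers with $0=\ell_1<1=\ell_2<\dots<\ell_s<k$. We call a finite set $X\subseteq\mathbb R^d$ a \emph{$(k,L)$-set} if its distances lie in $\{\delta_1,\dots,\delta_s\}$. Equivalently,
\[
M(x,y):=k-\tfrac12\|x-y\|^2\in L\qquad\text{for all distinct }x,y\in X.
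\]
Let $N_{k,L}(d)$ be the maximum size of a $(k,L)$-set in $\mathbb R^d$.

A \emph{$(v,k,L)$-system} is a family of $k$-subsets of a $v$-set, called blocks, whose pairwise intersection sizes lie in $L$. We identify blocks with their incidence vectors. Then $M(x,y)$ is the size of the intersection of $x$ and $y$, so a $(d+1,k,L)$-system is a $(k,L)$-set in a space of dimension $d$. Deza, Erd\H{o}s and Frankl \cite{DEF} proved that for large $v$ a $(v,k,L)$-system has at most
\[
\Phi(v):=\prod_{\ell\in L}\frac{v-\ell}{k-\ell}
\]
blocks. Related bounds for vectors with prescribed coordinates appear in \cite{DF}. We show that no assumption on coordinates is needed.

\begin{theorem}\label{thm:general}
Fix $k$ and $L$ as above.
\begin{itemize}
\item[$(i)$] We have $N_{k,L}(d)=O(d^{s-1})$, unless $k,\ell_1,\dots,\ell_s$ are integers and
\begin{equation}\label{eq:chain}
(\ell_2-\ell_1)\mid(\ell_3-\ell_2)\mid\dots\mid(k-\ell_s).
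\end{equation}
\item[$(ii)$] For all sufficiently large $d$, we have $N_{k,L}(d)\leq\Phi(d+1)$. Moreover, every $(k,L)$-set in $\mathbb R^d$ with at least $\Phi(d+\frac12)$ points is congruent to a $(d+1,k,L)$-system.
\end{itemize}
\end{theorem}

For example, let $L=\{0,1,\dots,s-1\}$ and let $k\geq s$ be an integer. Theorem \ref{thm:general} and the existence of Steiner systems \cite{Keevash} give
\[
N_{k,L}(d)=\binom{d+1}{s}\Big/\binom{k}{s}
\]
for all large $d$ such that $\binom{k-i}{s-i}$ divides $\binom{d+1-i}{s-i}$ for $0\leq i<s$. For two distances we obtain the exact value in every large dimension.

\begin{theorem}\label{thm:two}
Let $k\geq2$ be an integer.
\begin{itemize}
\item[$(i)$] For $d\geq d_0(k)$, the maximum size of a two-distance set in $\mathbb R^d$ with squared ratio $(k-1)/k$ is $D(d+1,k)$. Every set of this size is similar to the set of incidence vectors of a maximum packing on $d+1$ points.
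\item[$(ii)$] Let $0\leq\beta<\alpha<1$ and $(1-\beta)/(\alpha-\beta)=k$. For $d\geq d_0(\alpha,\beta)$, we have
\[
N_{\alpha,\beta}(d)=D(d,k).
\]
\end{itemize}
\end{theorem}

The proof recovers coordinates from the large regular simplices contained in $X$. Treating a large clique as an additional vector is an idea of Hoffman \cite{Hoffman}, developed by Woo and Neumaier \cite{WN}. Finding such cliques in a spherical code by Ramsey's theorem follows \cite{BDKS}; see also \cite{Bukh}. The exact bounds come from a count of dimensions: the points not described by the recovered coordinates occupy dimensions of their own, and each such dimension carries fewer points than one more coordinate would.

\section{Preliminaries}
Throughout, $k$ and $L$ are fixed, $d\geq1$, and $X\subseteq\mathbb R^d$ is a $(k,L)$-set. Implied constants depend only on $k$ and $L$, unless we say otherwise. We write $I$, $J$ and $\mathbf 1$ for the identity matrix, the all-one matrix and the all-one vector. Let $\gamma\leq1$ be the least distance between two elements of $L$, and let
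\[
\varphi:=\prod_{\ell\in L}(k-\ell)^{-1}
\]
be the leading coefficient of $\Phi$.

We have $M(x,x)=k$. If $\mu,\nu\in\mathbb R^X$ both have coordinate sum zero, then expanding $\|x-y\|^2$ gives
\begin{equation}\label{eq:identity}
\sum_{x,y\in X}\mu_x\nu_yM(x,y)=\Big(\sum_{x\in X}\mu_xx\Big)\cdot\Big(\sum_{y\in X}\nu_yy\Big).
\end{equation}
Hence $M$ is \emph{conditionally positive semidefinite}, that is, its quadratic form is nonnegative on $\mathbf 1^\perp$.

A \emph{simplex of type $\ell$} is a set $F\subseteq X$ with $M(x,y)=\ell$ for all distinct $x,y\in F$.

\begin{lemma}\label{lemma:independent}
If the restriction of $M$ to $Y\subseteq X$ is positive definite, then $|Y|\leq d+1$. In particular, every simplex has at most $d+1$ points.
\end{lemma}
\begin{proof}
By \eqref{eq:identity}, an affine dependence $\mu$ on $Y$ satisfies $\mu^TM\mu=0$. So $Y$ is affinely independent. On a simplex of type $\ell$ we have $M=(k-\ell)I+\ell J$, which is positive definite.
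\end{proof}

Apart from Ramsey's theorem, we use two known results.

\begin{theorem}[\cite{DEF}]\label{thm:DEF}
Let $k$ be a positive integer and $L'\subseteq\{0,1,\dots,k-1\}$. There are constants $v_0$ and $c$, depending only on $k$, such that for $v\geq v_0$ every $(v,k,L')$-system $\mathcal F$ satisfies
\[
|\mathcal F|\leq\prod_{\ell\in L'}\frac{v-\ell}{k-\ell}.
\]
If $L'=\{\ell_1<\dots<\ell_s\}$ with $s\geq2$ and $|\mathcal F|\geq cv^{s-1}$, then \eqref{eq:chain} holds.
\end{theorem}

\begin{theorem}[\cite{CY,CCLW}]\label{thm:packing}
For every fixed integer $k\geq2$, we have
\[
D(v,k)=\frac vk\left\lfloor\frac{v-1}{k-1}\right\rfloor-O(1).
\]
\end{theorem}

\section{Proof of Theorem \ref{thm:general}}
\subsection{Large simplices}
In this subsection we extend $M$ to the large simplices of $X$, and we bound the subsets of $X$ that contain no large simplex of small type. Put $c_0:=4sk^2/\gamma^2+1$.

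\begin{lemma}\label{lemma:constant}
Let $F$ be a simplex and $y\in X$. Then $M(y,\cdot)$ is constant on $F$ apart from at most $c_0$ points.
\end{lemma}
\begin{proof}
Let $F$ have type $\ell$. Suppose that $F_1,F_2\subseteq F\setminus\{y\}$ have $h$ points each, and that $M(y,\cdot)$ equals $p$ on $F_1$ and $q\neq p$ on $F_2$. Let $z_1,z_2$ be the centroids of $F_1,F_2$. By \eqref{eq:identity},
\[
\|z_1-z_2\|^2=\frac{2(k-\ell)}h,\qquad (z_1-z_2)\cdot\Big(y-\frac{z_1+z_2}2\Big)=p-q.
\]
The diameter of $X$ is at most $\sqrt{2k}$, so the Cauchy--Schwarz inequality gives $\gamma^2\leq4k^2/h$. Thus at most one value is taken more than $4k^2/\gamma^2$ times on $F\setminus\{y\}$.
\end{proof}

Let $t:=\lceil2k/\gamma^2\rceil+3$. There are finitely many symmetric matrices of order at most $t$ with entries in $L\cup\{k\}$, and conditional positive semidefiniteness is a closed condition. Hence there is $\eta>0$ such that any of these matrices that is entrywise within $\eta$ of a conditionally positive semidefinite matrix is itself conditionally positive semidefinite. Fix an integer
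\[
m>\max\{2c_0t,\ 3c_0k/\eta\}.
\]
We call a simplex \emph{large} if it has at least $m$ points. Let $\widehat X$ consist of the large simplices and the points of $X$, where points are regarded as singletons.

\begin{lemma}\label{lemma:extension}
For all $P,Q\in\widehat X$, the function $M$ takes one value on more than half of $P\times Q$. Denote this value by $M(P,Q)$. Let $P_1,\dots,P_h\in\widehat X$ with $h\leq t$.
\begin{itemize}
\item[$(i)$] Every large simplex $F$ contains a point $y$ with $M(y,P_i)=M(F,P_i)$ for all $i$.
\item[$(ii)$] The matrix $\big(M(P_i,P_j)\big)_{i,j}$ is conditionally positive semidefinite.
\end{itemize}
\end{lemma}
\begin{proof}
If $P$ or $Q$ is a point, then the value $M(P,Q)$ exists by Lemma \ref{lemma:constant}, and it is taken on all but a fraction $c_0/m$ of $P\times Q$.

Now let $P$ and $Q$ be large simplices. For all but a fraction $2c_0/m$ of the pairs $(x,y)\in P\times Q$, we have $M(x,Q)=M(x,y)=M(P,y)$. By averaging over $y$, there is a number $p$ such that $M(x,Q)=p$ for all but a fraction $2c_0/m$ of the points $x\in P$. Then $M=p$ on all but a fraction $3c_0/m<1/2$ of $P\times Q$. So $M(P,Q)$ exists and equals $p$.

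We have also shown that each condition in $(i)$ fails for at most a fraction $2c_0/m$ of the points of $F$. Since $2c_0t<m$, part $(i)$ follows.

For $(ii)$, consider the matrix whose $(i,j)$-entry is the average of $M$ over $P_i\times P_j$. It is conditionally positive semidefinite by \eqref{eq:identity}. Its entries differ from $M(P_i,P_j)$ by at most $3c_0k/m<\eta$.
\end{proof}

If $F$ is a large simplex, then $M(F,P)\in L$ for every $P\in\widehat X$, and $M(F,F)$ is the type of $F$. For $P,Q,R\in\widehat X$, define
\[
\langle P,Q\rangle_R:=M(P,Q)-M(P,R)-M(Q,R)+M(R,R).
\]
By Lemma \ref{lemma:extension} $(ii)$, the restriction of $\langle\cdot,\cdot\rangle_R$ to any $t-1$ elements of $\widehat X$ is a Gram matrix. In particular,
\begin{equation}\label{eq:null}
\langle P,P\rangle_R\geq0,\qquad\text{and}\qquad\langle P,P\rangle_R=0\ \text{ implies }\ \langle P,Q\rangle_R=0.
\end{equation}

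\begin{lemma}\label{lemma:size}
Let $1\leq i\leq s$. If $Y\subseteq X$ contains no large simplex of type at most $\ell_i$, then $|Y|=O(d^{s-i})$.
\end{lemma}
\begin{proof}
Call a subset of $X$ \emph{$i$-low} if $M(x,y)\leq\ell_i$ for all its pairs of distinct points. By Ramsey's theorem, it is enough to prove the following for every integer $\omega\geq1$: if $Y$ has no $i$-low subset of size $\omega$, then $|Y|=O_\omega(d^{s-i})$.

We use downward induction on $i$ and, for fixed $i$, induction on $\omega$. If $i=s$, then $|Y|<\omega$. If $\omega=1$, then $Y$ is empty. Let $i<s$ and $\omega\geq2$, and put $\ell:=\ell_{i+1}$ and $h:=\max\{m,\lceil\omega c_0\rceil\}$.

A subset of $Y$ without an $h$-point simplex of type $\ell$ has only $(i+1)$-low subsets of bounded size, again by Ramsey's theorem. By the case $i+1$, such a subset has $O_\omega(d^{s-i-1})$ points. We may therefore assume that $Y$ contains an $h$-point simplex $F$ of type $\ell$. Partition $Y$ into $Y_<$, $Y_=$ and $Y_>$ according to whether $M(y,F)$ is less than, equal to, or greater than $\ell$.

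\emph{The set $Y_<$.} By Lemma \ref{lemma:constant} and the choice of $h$, an $i$-low subset of $Y_<$ of size $\omega-1$ could be enlarged by a point of $F$. So there is no such subset, and $|Y_<|=O_\omega(d^{s-i})$ by induction on $\omega$.

\emph{The set $Y_>$.} Suppose that $F'\subseteq Y_>$ is a large simplex of type $\ell$. Lemma \ref{lemma:extension} $(i)$ gives $M(F',F)>\ell$, so $\langle F',F'\rangle_F<0$. This contradicts \eqref{eq:null}. Hence $|Y_>|=O_\omega(d^{s-i-1})$.

\emph{The set $Y_=$.} Join distinct points $x,y\in Y_=$ by an edge if $M(x,y)\neq\ell$. Suppose that the neighbourhood of $x$ contains a large simplex $F'$ of type $\ell$. Then $M(F',F)=\ell$, so $\langle F',F'\rangle_F=0$. By \eqref{eq:null},
\[
0=\langle F',x\rangle_F=M(F',x)-\ell,
\]
which contradicts the definition of the edges. Thus the graph has maximum degree $O_\omega(d^{s-i-1})$. Its independent sets are simplices, so they have at most $d+1$ points. Hence $|Y_=|=O_\omega(d^{s-i})$.
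\end{proof}

\subsection{From points to blocks}
We next show that most of a large $(k,L)$-set is a set system. The number of remaining points is controlled by the number of dimensions that this system leaves unused.

\begin{lemma}\label{lemma:structure}
There is a constant $C$ with the following property. If $|X|>Cd^{s-1}$, then there are a finite set $V$, a subset $X_1\subseteq X$, and, for each $y\in X$, a vector $b_y\in\mathbb R^V$ and a number $\varepsilon_y\in L$, such that:
\begin{itemize}
\item[$(i)$] For every $y\in X$, we have $\|b_y\|^2\leq k$ and $b_y(a)+\varepsilon_y\in L$ for all $a\in V$.
\item[$(ii)$] For every $x\in X_1$, the vector $b_x$ is the incidence vector of a $k$-set, $\varepsilon_x=0$, and
\begin{equation}\label{eq:coordinates}
M(x,y)=b_x\cdot b_y+\varepsilon_y\qquad\text{for all }y\in X.
\end{equation}
\item[$(iii)$] The rank $\rho$ of $\{b_x:x\in X_1\}$ is at most $d+1$, and
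\[
|X\setminus X_1|\leq C(d+2-\rho)d^{s-2}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
By Lemma \ref{lemma:size}, if $C$ is large enough, then $X$ contains a large simplex $Z$ of type $0$. For $P,Q\in\widehat X$, put
\[
\varepsilon_P:=M(P,Z),\qquad\langle P,Q\rangle:=\langle P,Q\rangle_Z=M(P,Q)-\varepsilon_P-\varepsilon_Q.
\]
Let $X':=\{x\in X:\varepsilon_x=0\}$. A large simplex $F\subseteq X\setminus X'$ has $\varepsilon_F\geq1$. Since $\langle F,F\rangle\geq0$, its type is at least $2$. Lemma \ref{lemma:size} gives
\begin{equation}\label{eq:first}
|X\setminus X'|=O(d^{s-2}).
\end{equation}

\textbf{Step 1: Coordinates.}
Let $\mathcal U$ be the set of large simplices $F$ of type $1$ with $\varepsilon_F=0$. Each satisfies $\langle F,F\rangle=1$. Let $V$ be a maximal subset of $\mathcal U$ whose members are pairwise orthogonal with respect to $\langle\cdot,\cdot\rangle$. For $P\in\widehat X$ and $a\in V$, define
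\[
b_P(a):=\langle P,a\rangle=M(P,a)-\varepsilon_P.
\]
Every nonzero entry of $b_P$ has absolute value at least $\gamma$. Bessel's inequality applies to $P$ and any $t-2$ elements of $V$, and $\langle P,P\rangle\leq k$. Hence $b_P$ has at most $k/\gamma^2$ nonzero entries, and $\|b_P\|^2\leq k$. This proves $(i)$.

Put
\[
S(P,Q):=\langle P,Q\rangle-b_P\cdot b_Q.
\]
The elements $P$ and $Q$, together with the supports of $b_P$ and $b_Q$, make up at most $t-1$ elements of $\widehat X$. We may therefore represent them by vectors. On $\{P,Q\}$, the function $S$ is then the Gram matrix of the projections of $P$ and $Q$ orthogonal to those supports. Consequently
\begin{equation}\label{eq:Snull}
S(P,P)\geq0,\qquad\text{and}\qquad S(P,P)=0\ \text{ implies }\ S(P,Q)=0.
\end{equation}

\textbf{Step 2: The matrix $S$ is sparse.}
We claim that for every $x\in X'$,
\begin{equation}\label{eq:sparse}
|\{y\in X':S(x,y)\neq0\}|=O(d^{s-2}).
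\end{equation}
By Lemma \ref{lemma:size}, it suffices to show that this set contains no large simplex $F$ of type $0$ or $1$. Suppose that it does. Then $\varepsilon_F=0$. If $F$ has type $0$, then $\langle F,F\rangle=0$. If $F$ has type $1$, then by the maximality of $V$ some entry of $b_F$ is a nonzero element of $L$, so $\|b_F\|^2\geq1=\langle F,F\rangle$. In both cases $S(F,F)\leq0$, and \eqref{eq:Snull} gives $S(x,F)=0$.

By Lemma \ref{lemma:extension} $(i)$, some $y\in F$ satisfies $M(y,x)=M(F,x)$ and $M(y,a)=M(F,a)$ for all $a$ in the support of $b_x$. For this point, $S(x,y)=S(x,F)=0$. This contradiction proves \eqref{eq:sparse}.

\textbf{Step 3: The blocks.}
Let $X'':=\{x\in X':S(x,x)=0\}$. For $x\in X''$, the entries of $b_x$ lie in $L$, we have $\|b_x\|^2=k$, and \eqref{eq:coordinates} holds by \eqref{eq:Snull}. Define
\[
X_1:=\{x\in X'':b_x\in\{0,1\}^V\}.
\]
Then $(ii)$ holds.

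On $X''$, the matrix $M$ is the Gram matrix of the vectors $b_x$. By Lemma \ref{lemma:independent}, these vectors have rank at most $d+1$. Each has at most $k$ nonzero entries, and the supports of a basis cover all the supports. So their supports have at most $k(d+1)$ elements in total.

If $s=2$, then $X''=X_1$. Let $s\geq3$, and fix $a\in V$. If $x,y\in X''$ satisfy $b_x(a),b_y(a)>1$, then $M(x,y)=b_x\cdot b_y\geq\ell_3^2>\ell_3$. By Lemma \ref{lemma:size}, there are $O(d^{s-3})$ such points for each $a$. In either case,
\begin{equation}\label{eq:second}
|X''\setminus X_1|=O(d^{s-2}).
\end{equation}

\textbf{Step 4: The remaining points.}
Let $Y$ be a maximal subset of $X'\setminus X''$ on which $S$ is diagonal. Choose $Y_0\subseteq X_1$ of size $\rho$ such that the vectors $b_x$ with $x\in Y_0$ are linearly independent. For $\mu\in\mathbb R^{Y_0\cup Y}$, we have
\[
\mu^TM\mu=\Big\|\sum_{x\in Y_0\cup Y}\mu_xb_x\Big\|^2+\sum_{y\in Y}S(y,y)\mu_y^2,
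\]
and this is positive unless $\mu=0$. Lemma \ref{lemma:independent} gives $|Y|\leq d+1-\rho$. By \eqref{eq:sparse} and the maximality of $Y$,
\[
|X'\setminus X''|=O\big((d+1-\rho)d^{s-2}\big).
\]
Together with \eqref{eq:first} and \eqref{eq:second}, this proves $(iii)$.
\end{proof}

\subsection{The rank of the incidence matrix}
The system in Lemma \ref{lemma:structure} may use more than $d+1$ elements of $V$, because its incidence matrix need not have full rank. For a nearly extremal set, we now find a large subsystem of full rank. In this subsection $k$ is an integer and $L\subseteq\mathbb Z$.

\begin{lemma}\label{lemma:rank}
Fix $K>0$, and allow implied constants to depend on $K$. Let $d$ be sufficiently large and $|X|\geq\Phi(d)-Kd^{s-1}$. In the notation of Lemma \ref{lemma:structure}, there are $X_0\subseteq X_1$ and $W\subseteq V$ such that, with $v:=|W|$:
\begin{itemize}
\item[$(i)$] the vectors $b_x$ with $x\in X_0$ are supported on $W$ and span $\mathbb R^W$;
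\item[$(ii)$] $d-O(1)\leq v\leq d+1$;
\item[$(iii)$] $|X|\leq|X_0|+\frac{\varphi}{20}(d+2-v)d^{s-1}$.
\end{itemize}
\end{lemma}
\begin{proof}
Regard the points of $X_1$ as blocks in $V$, and put $\Delta:=\varphi d^{s-1}/(40k)$. Choose $W\subseteq V$ to maximize
\[
|\{x\in X_1:b_x\text{ is supported on }W\}|-\Delta|W|.
\]
Let $X_0$ be the set of blocks contained in $W$, and let $\rho_0$ be their rank.

By maximality, every element of $W$ lies in at least $\Delta$ blocks of $X_0$. In particular, $W$ is covered by the blocks of a basis, so $v\leq k\rho_0\leq k(d+1)$. Extending such a basis within $X_1$ shows that adding at most $k(\rho-\rho_0)$ elements to $W$ gives a set containing every block of $X_1$. By maximality again, $|X_1\setminus X_0|\leq\Delta k(\rho-\rho_0)$. With Lemma \ref{lemma:structure} $(iii)$, we obtain for large $d$
\begin{equation}\label{eq:outside}
|X|\leq|X_0|+\frac{\varphi}{20}(d+2-\rho_0)d^{s-1}.
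\end{equation}
It remains to prove that $\rho_0\geq d-O(1)$ and $\rho_0=v$.

Let $B$ be the $W\times X_0$ incidence matrix. Write $BB^T=R+E$, where $R$ is diagonal and $E$ has zero diagonal. The diagonal entries of $R$ are at least $\Delta$. The blocks through two given elements have pairwise intersection sizes in $L\setminus\{0,1\}$, so the entries of $E$ are $O(d^{s-2})$ by Theorem \ref{thm:DEF}. The symmetric matrix $R^{-1/2}ER^{-1/2}$ has the eigenvalue $-1$ with multiplicity $v-\rho_0$. Its entries are $O(1/d)$, and hence
\[
v-\rho_0\leq\operatorname{tr}\big((R^{-1/2}ER^{-1/2})^2\big)=O(v^2/d^2)=O(1).
\]

Theorem \ref{thm:DEF} now gives $|X_0|\leq\varphi\rho_0^s+O(d^{s-1})$. If $\rho_0\leq d$, then \eqref{eq:outside} and the lower bound on $|X|$ yield
\[
\varphi(d-\rho_0)d^{s-1}\leq\varphi(d^s-\rho_0^s)\leq\frac{\varphi}{20}(d-\rho_0)d^{s-1}+O(d^{s-1}).
\]
Thus $\rho_0\geq d-O(1)$. It follows that $v=d+O(1)$ and, by \eqref{eq:outside}, that $|X_0|\geq\Phi(v)-O(d^{s-1})$.

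Put $\lambda:=\prod_{i=3}^s(v-\ell_i)/(k-\ell_i)$, so that $\lambda=O(d^{s-2})$. By Theorem \ref{thm:DEF}, the matrix $E':=\lambda(J-I)-E$ has nonnegative entries. Their sum is
\[
v(v-1)\lambda-k(k-1)|X_0|=k(k-1)\big(\Phi(v)-|X_0|\big)=O(d^{s-1}).
\]
Suppose that $BB^Tf=0$ for a unit vector $f$. From $Rf=-Ef$ we get
\[
\Delta\|f\|_\infty\leq\lambda\|f\|_1\leq\lambda\sqrt v,
\]
so $\|f\|_\infty^2=O(1/d)$. Therefore $|f^TE'f|=O(d^{s-2})$, and
\[
0=f^TRf+\lambda f^T(J-I)f-f^TE'f\geq\Delta-O(d^{s-2}).
\]
This is impossible for large $d$. Hence $\rho_0=v$.
\end{proof}

If this subsystem uses every dimension, then all the other points are blocks as well.

\begin{lemma}\label{lemma:complete}
If $v=d+1$ in Lemma \ref{lemma:rank} and $d\geq4k^2$, then $X$ is congruent to a $(d+1,k,L)$-system.
\end{lemma}
\begin{proof}
By \eqref{eq:coordinates}, the map $x\mapsto b_x$ preserves distances on $X_0$. Its image affinely spans the hyperplane $\{z\in\mathbb R^W:z\cdot\mathbf 1=k\}$, which has dimension $d$. So the map extends to an isometry from $\mathbb R^d$ onto this hyperplane, and we identify the two spaces.

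Let $y\in X$, let $b$ be the restriction of $b_y$ to $W$, and put $\sigma:=b\cdot\mathbf 1$. Since $b$ is an integer vector,
\begin{equation}\label{eq:sigma}
|\sigma|\leq\|b\|^2\leq k.
\end{equation}
For all $x\in X_0$, we have
\[
x\cdot y+\frac{k-\|y\|^2}{2}=M(x,y)=x\cdot b+\varepsilon_y.
\]
These vectors $x$ span $\mathbb R^W$ and satisfy $x\cdot\mathbf 1=k$. Hence $y=b+\tau\mathbf 1$, where $2k\tau=\|y\|^2+2\varepsilon_y-k$. From $y\cdot\mathbf 1=k$ we get $\tau v=k-\sigma$, and so $\|y\|^2=\|b\|^2+\tau(k+\sigma)$. Substitution gives
\[
\frac{(k-\sigma)^2}{v}=\|b\|^2+2\varepsilon_y-k.
\]
The right side is an integer, and the left side lies in $[0,1)$. Thus $\sigma=k$, $\tau=0$ and $y=b$. Now \eqref{eq:sigma} gives $\|b\|^2=b\cdot\mathbf 1=k$, so $y$ is the incidence vector of a $k$-subset of $W$.
\end{proof}

\subsection{Proof}
\begin{proof}[Proof of Theorem \ref{thm:general}]
$(i)$ Let $|X|>C'd^{s-1}$, where $C'$ is a sufficiently large constant. By Lemma \ref{lemma:structure}, we have $|X_1|>(C'-3C)d^{s-1}$. In particular, $X_1$ is nonempty, so $k$ is an integer. The blocks of $X_1$ have rank at most $d+1$, so they cover at most $k(d+1)$ elements. They therefore form a $(k(d+1),k,L\cap\mathbb Z)$-system. For large $C'$, the first part of Theorem \ref{thm:DEF} forces $|L\cap\mathbb Z|=s$, and the second part gives \eqref{eq:chain}.

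$(ii)$ Let $d$ be large and $|X|\geq\Phi(d+\frac12)$. By $(i)$, the numbers $k$ and $\ell_i$ are integers, and Lemma \ref{lemma:rank} applies with $K=1$. Suppose that $j:=d+1-v\geq1$. Then $d+2-v\leq2j$, and Theorem \ref{thm:DEF} gives
\[
|X|\leq\Phi(v)+\frac{\varphi}{10}\,jd^{s-1}.
\]
On the other hand, $j=O(1)$ and $s\geq2$, so
\[
\Phi\big(d+\tfrac12\big)-\Phi(v)=\big(j-\tfrac12\big)(s\varphi+o(1))d^{s-1}\geq(\varphi-o(1))\,jd^{s-1}.
\]
This contradicts the lower bound on $|X|$. Hence $v=d+1$, and $X$ is congruent to a $(d+1,k,L)$-system by Lemma \ref{lemma:complete}. Theorem \ref{thm:DEF} then gives $|X|\leq\Phi(d+1)$. Sets with fewer than $\Phi(d+\frac12)$ points satisfy this bound trivially.
\end{proof}

\section{Proof of Theorem \ref{thm:two}}
In this section $L=\{0,1\}$, so $s=2$ and $\varphi=1/(k(k-1))$. We first show that each new element increases the packing number by a linear amount, whatever the divisibility properties of $v$.

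\begin{lemma}\label{lemma:increment}
For all sufficiently large $v$ and all integers $j\geq1$,
\[
D(v+j,k)-D(v,k)\geq\frac{\varphi}{2}\,jv.
\]
\end{lemma}
\begin{proof}
By Theorem \ref{thm:packing}, the left side is at least $\frac jk\lfloor\frac{v-1}{k-1}\rfloor-O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
By Theorem \ref{thm:packing}, we have $D(d,k)\geq\Phi(d)-Kd$ for some $K=K(k)$. So for large $d$, Lemma \ref{lemma:rank} applies to every $(k,L)$-set $X\subseteq\mathbb R^d$ with $|X|\geq D(d,k)$. Since $X_0$ is a packing on $v$ elements, it gives
\begin{equation}\label{eq:twobound}
|X|\leq D(v,k)+\frac{\varphi}{20}(d+2-v)d,\qquad d-O(1)\leq v\leq d+1.
\end{equation}

$(i)$ Packings on $d+1$ elements show that the maximum is at least $D(d+1,k)$. Let $X$ be a set of maximum size, scaled to be a $(k,L)$-set. If $j:=d+1-v\geq1$, then \eqref{eq:twobound} and Lemma \ref{lemma:increment} give
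\[
|X|\leq D(v,k)+\frac{\varphi}{10}\,jd<D(d+1,k),
\]
a contradiction. So $v=d+1$. By Lemma \ref{lemma:complete}, the set $X$ is congruent to a packing on $d+1$ elements. This proves $(i)$.

$(ii)$ Put
\[
\theta:=\frac{\beta}{\alpha-\beta}\geq0,\qquad H:=I+\frac{\theta}{k^2}J.
\]
The matrix $H$ is positive definite, and $b^THb'=b\cdot b'+\theta$ for incidence vectors $b,b'$ of $k$-sets. Equip $\mathbb R^d$ with the inner product given by $(\alpha-\beta)H$. The blocks of a packing on $d$ elements then become unit vectors with inner products in $\{\alpha,\beta\}$. Thus $N_{\alpha,\beta}(d)\geq D(d,k)$.

Conversely, take $N_{\alpha,\beta}(d)$ unit vectors in $\mathbb R^d$ with inner products in $\{\alpha,\beta\}$, and multiply them by $(\alpha-\beta)^{-1/2}$. We obtain a $(k,L)$-set $X$ with Gram matrix $M+\theta J$. Apply Lemma \ref{lemma:rank}. The Gram matrix of $X_0$ is $B^THB$, where $B$ is the $W\times X_0$ incidence matrix and $H$ has order $v$. This matrix has rank $v$, so $v\leq d$. If $j:=d-v\geq1$, then \eqref{eq:twobound} and Lemma \ref{lemma:increment} give
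\[
|X|\leq D(v,k)+\frac{3\varphi}{20}\,jd<D(d,k),
\]
a contradiction. So $v=d$. We may therefore identify $\mathbb R^d$ with $\mathbb R^W$, equipped with the inner product given by $H$, in such a way that $x=b_x$ for all $x\in X_0$.

Let $y\in X$. Write $b$ for the restriction of $b_y$ to $W$, and put $\sigma:=b\cdot\mathbf 1$ and $\varepsilon:=\varepsilon_y\in\{0,1\}$. As before, \eqref{eq:sigma} holds. By \eqref{eq:coordinates}, we have $x^THy=x\cdot b+\varepsilon+\theta$ for all $x\in X_0$. Since $X_0$ spans $\mathbb R^W$,
\begin{equation}\label{eq:Hy}
Hy=b+\frac{\varepsilon+\theta}{k}\mathbf 1.
\end{equation}
The matrix $H$ is the identity on $\mathbf 1^\perp$ and multiplies $\mathbf 1$ by $1+\theta d/k^2$. Hence
\[
k+\theta=y^THy=\|b\|^2-\frac{\sigma^2}{d}+\frac{\big(k\sigma+d(\varepsilon+\theta)\big)^2}{d(k^2+\theta d)},
\]
which rearranges to
\[
(k+\theta-\|b\|^2)(k^2+\theta d)=2k\sigma(\varepsilon+\theta)-\theta\sigma^2+d(\varepsilon+\theta)^2.
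\]
This is a linear equation in $d$. By \eqref{eq:sigma}, its coefficients belong to a finite set that depends only on $k$ and $\theta$. For large $d$ it must therefore hold identically, that is,
\begin{align}
\theta(k+\theta-\|b\|^2)&=(\varepsilon+\theta)^2,\label{eq:linear}\\
k^2(k+\theta-\|b\|^2)&=2k\sigma(\varepsilon+\theta)-\theta\sigma^2.\label{eq:constant}
\end{align}

\textbf{Case 1:} $\theta=0$.
Then \eqref{eq:linear} gives $\varepsilon=0$, and \eqref{eq:constant} gives $\|b\|^2=k$.

\textbf{Case 2:} $\theta>0$.
Eliminating $\|b\|^2$ gives $\big(k(\varepsilon+\theta)-\theta\sigma\big)^2=0$. Since $\sigma\leq k$, this forces $\varepsilon=0$ and $\sigma=k$.

In both cases $\varepsilon=0$, so $b\in\{0,1\}^W$ by Lemma \ref{lemma:structure} $(i)$, and $b$ has exactly $k$ entries equal to $1$. Then \eqref{eq:Hy} reads $Hy=Hb$, so $y=b$. Thus $X$ is a packing on $d$ elements, and $|X|\leq D(d,k)$.
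\end{proof}

\section{Concluding remarks}
Theorem \ref{thm:two} solves the two-distance problem with fixed distances in high dimensions, in Euclidean space and on the sphere, in all cases of superlinear growth. It says nothing about the cases of linear growth. Our argument also gives no useful value of $d_0(k)$, because it applies Ramsey's theorem repeatedly.

Some threshold is necessary. When $k-1$ is a power of $2$, de Caen's equiangular lines \cite{deCaen} give a two-distance set with squared ratio $(k-1)/k$ and $8(k-1)^4$ points in dimension $6(k-1)^2-1$. Since $D(d+1,k)\leq d(d+1)/(k(k-1))$, the threshold $d_0(k)$ is at least of order $k^3$ for these $k$. We expect polynomial growth.

\begin{Conj}
There is an absolute constant $C$ such that Theorem \ref{thm:two} $(i)$ holds for all $k\geq2$ and all $d\geq k^C$.
\end{Conj}

For $s\geq3$, Theorem \ref{thm:general} identifies the extremal sets only when some $(d+1,k,L)$-system has at least $\Phi(d+\frac12)$ blocks. The following natural case is not fully covered.

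\begin{Question}
Let $k>s\geq3$ be integers and $L=\{0,1,\dots,s-1\}$. Is $N_{k,L}(d)$ equal to the maximum size of a $(d+1,k,L)$-system for all large $d$?
\end{Question}

Finally, $\Phi(d+\frac12)$ cannot be replaced by $\Phi(d)$ in Theorem \ref{thm:general}. Let $k=4$ and $L=\{0,1,2\}$. Take the blocks of a Steiner quadruple system on $d$ points, together with the vectors $2e_1,\dots,2e_d$. This is a $(k,L)$-set in $\mathbb R^d$ with $\Phi(d)+d$ points. It is not congruent to any system of $4$-sets. Indeed, such a system would have the same Gram matrix, so twice one of its incidence vectors would be the sum of the incidence vectors of four disjoint blocks. This example lies on a sphere about the origin, so the direct analogue of Theorem \ref{thm:two} $(ii)$ fails for three inner products.

\begin{Question}
For $s\geq3$ fixed nonnegative inner products and large $d$, which spherical codes of size $\Theta(d^s)$ are extremal?
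\end{Question}

\end{document}
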